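\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assu}[theorem]{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\les}{\lesssim}

\begin{document}

\title[The anelastic limit with a vacuum boundary]{The anelastic limit of the
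Euler equations with a physical vacuum boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the simultaneous low Mach and low Froude number limit of the Euler
equations for a perfect gas which is confined by a potential and surrounded by
vacuum. The boundary of the gas is free, and the sound speed vanishes on it. For
every dimension, every adiabatic exponent $\gamma>1$ and ill-prepared initial
data, we prove that smooth solutions exist and stay bounded, up to the free
boundary, on a time interval independent of the Mach number. We deduce that they
converge to the solution of the anelastic equations with degenerate density. For
$\gamma=2$ this derives the lake equations from the shallow water equations with
a moving shoreline. The proof adapts the method by which T.~Alazard \cite{Al}
treated heat-conducting fluids.
\end{abstract}

\maketitle
\tableofcontents

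\section{Introduction}

A gas of constant entropy at rest in a potential well does not fill the space.
Its density falls to zero at a finite distance, and so does the speed of sound.
The water of a lake with sloping shores is in the same situation. These
equilibria are the reference states of the anelastic approximation of Ogura and
Phillips \cite{OP} and of the lake equations. Yet the derivations of these models
for classical inviscid flows assume that the reference density is bounded from
below, which removes the surface of the gas and the shore of the lake.

The purpose of this paper is to justify the limit when the surface is present
and free to move.

\subsection{The equations}
Let $d\ge1$, $\gamma>1$ and $D_t=\partial_t+u\cdot\nabla$. When the Mach number
and the Froude number are both equal to $\eps$, the Euler equations for a perfect
gas in the potential $-b$ are
\begin{equation}\label{euler}
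\partial_t\rho+\dv(\rho u)=0,\qquad
\rho D_tu+\frac{\nabla \mathsf p}{\eps^2}=\frac{\rho\nabla b}{\eps^2},\qquad
D_t\Theta=0 .
\end{equation}
Here $\Theta$ is the potential temperature and
$\mathsf p=\frac{\gamma-1}{\gamma}(\rho\Theta)^\gamma$. The equations hold in the
unknown domain $\cO_t=\{\rho(t)>0\}$, which is carried by the flow. Put
\[
\kappa=\gamma-1,\qquad \alpha=1/\kappa,\qquad r=(\rho\Theta)^{\kappa}.
\]
Then \eqref{euler} becomes
\begin{equation}\label{eulerr}
D_tr+\kappa r\dv u=0,\qquad D_tu+\eps^{-2}(\Theta\nabla r-\nabla b)=0,\qquad
D_t\Theta=0 .
\end{equation}
The state $(r,u,\Theta)=(b,0,1)$ is an equilibrium in $\Omega=\{b>0\}$.

\begin{assu}\label{assu}
The function $b$ belongs to $C^\infty(\R^d)$ and is a negative constant outside
a ball. The set $\Omega$ is nonempty and connected, and $\nabla b\neq0$ wherever
$b=0$.
\end{assu}

Only the values of $b$ near $\overline\Omega$ will matter. The last condition
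says that $r$ vanishes to first order at the surface, which is the \emph{physical
vacuum} condition. We look for solutions of the form
\[
r=b+\eps q,\qquad \Theta=1+\eps^2\theta ,
\]
for which the acoustic, kinetic and buoyant energies have the same size. The
system to be studied is
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&D_tq+\frac1\eps\bigl(u\cdot\nabla b+\kappa r\dv u\bigr)=0,\\
&D_tu+\frac1\eps\Theta\nabla q+\theta\nabla b=0,\\
&D_t\theta=0,
\end{aligned}
\right.
\end{equation}
in $\cO_t$, with $r=0$ on $\partial\cO_t$. For $d=2$, $\gamma=2$ and $\theta=0$,
these are the shallow water equations in a basin of depth $b$.

\smallbreak
The low Mach number limit for classical solutions goes back to Klainerman and
Majda \cite{KM}. Singular operators with variable coefficients were handled by
M\'etivier and Schochet \cite{MS}, and by Alazard \cite{Al} in the presence of
heat conduction. When the reference density is bounded from below, the anelastic
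limit was proved by Masmoudi \cite{Ma} and by Feireisl, M\'alek, Novotn\'y and
Stra\v{s}kraba \cite{FMNS} for viscous weak solutions, and by Bresch and
M\'etivier \cite{BM2} for inviscid classical solutions. See \cite{OW} for a
recent result on viscous flows in a bounded domain, and \cite{DG} for a geometric
interpretation of the limit. The lake equations with vanishing depth were solved
in \cite{BM1}. With a vacuum free boundary, Ou \cite{Ou} proved the low Mach and
low Froude number limit for viscous flows in dimension one. Related questions
without vacuum are the incompressible limit for a liquid with a free surface
\cite{LiLu} and the lifespan of water waves over a large topography \cite{MG,FM}.

For fixed $\eps$, the physical vacuum problem was solved locally in time by
Coutand and Shkoller \cite{CS}, Jang and Masmoudi \cite{JM}, and Ifrim and Tataru
\cite{IT}. See also \cite{LL} for variable entropy and \cite{LM} for the
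one-dimensional shoreline problem. Results of this kind give for \eqref{sys} a
time of existence of order $\eps$. To our knowledge, neither a lifespan
independent of $\eps$ nor the limit has been obtained for classical solutions
with a vacuum boundary in dimension $d\ge2$.

\subsection{Uniform stability}
Throughout the paper, $N$ is a fixed integer with
\begin{equation}\label{N}
N\ge 4d+2\lceil\alpha\rceil+8 .
\end{equation}

\begin{theorem}\label{T1}
Let $(q_0,u_0,\theta_0)\in C_c^\infty(\R^d)$. There are positive numbers
$\eps_0$, $T$ and $M$, depending only on $d,\gamma,b,N$ and on a bound for the
$C^N$ norm of the data, with the following property. For $0<\eps\le\eps_0$,
system \eqref{sys} with these data on $\cO_0=\{b+\eps q_0>0\}$ has a unique
solution $(q^\eps,u^\eps,\theta^\eps)$ on $[0,T]$ which is smooth up to the free
boundary, and
\[
\sup_{t\in[0,T]}\|(q^\eps,u^\eps,\theta^\eps)(t)\|_{C^2(\overline{\cO_t})}\le M .
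\]
\end{theorem}

\begin{remark}
\textbf{i.} The data are subject to no smallness, symmetry or compatibility
condition. In particular $u_0$ need not be tangent to the boundary, and
$\partial_tu^\eps$ is in general of size $1/\eps$.

\noindent\textbf{ii.} The change of variables $t'=t/\eps$, $u'=\eps u$ removes
$\eps$ from \eqref{eulerr}. Thus a perturbation of size $\eps$ of a lake at rest
stays smooth and of size $\eps$, shoreline included, for a time $T/\eps$.

\noindent\textbf{iii.} We do not treat self-gravitation, rigid walls, or entropy
variations larger than $\eps^2$. We have not tried to optimize \eqref{N}.
\end{remark}

There are three obstacles. First, the singular operator has variable
coefficients, so that differentiating in $x$ creates terms of size $1/\eps$.
Second, time and space derivatives carry different weights. The acoustic operator
acts like $\sqrt r\,\nabla$, and near the boundary two of its powers are needed
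to control one space derivative. Convection is therefore of \emph{higher} order
than sound, and $\eps\partial_t$ is not equivalent to the acoustic operator.
Third, the singular operator in \eqref{sys} is not skew-symmetric for the natural
weights $r^{\alpha-1}$ and $r^\alpha$. The defect is unbounded in the energy
space.

Heat conduction creates similar obstacles for the full Navier--Stokes equations,
and we follow the plan by which they are overcome in \cite{Al}. One applies
powers of an operator built from $\eps\partial_t$ and modified so as to have the
right weight. One restores skew-symmetry by a change of unknown. The fast
components are then read off the equations by induction, and the slow ones are
estimated separately. In \cite{Al} the operator is a smoothed version of
$\eps\partial_t$, and the velocity is corrected by a temperature gradient. Here
the operator is $Z=\eps D_t$, and the corrected unknown is
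$Z^Nq-\eps\nabla q\cdot Z^{N-1}u$.

Several tools come from the work of Ifrim and Tataru \cite{IT} at fixed Mach
number. We use their weighted spaces. They also build energies from material
derivatives, with a correction of the same kind, which is a good unknown in the
sense of Alinhac \cite{Ali}. Our div--curl estimate is a version of their
coercivity bounds, which we obtain from one identity without localization.

\subsection{The anelastic limit}
The formal limit of \eqref{sys} is the anelastic system in $\Omega$:
\begin{equation}\label{anel}
\left\{
\begin{aligned}
&\partial_tv+v\cdot\nabla v+\nabla\pi+\vartheta\nabla b=0,\\
&\dv(b^\alpha v)=0,\\
&\partial_t\vartheta+v\cdot\nabla\vartheta=0 .
\end{aligned}
\right.
\end{equation}
Let $\cH=L^2(\Omega,b^\alpha dx;\R^d)$, and let $\PP$ be the orthogonal
projection in $\cH$ onto the fields orthogonal to all gradients of Lipschitz
functions. A Lipschitz field $v$ satisfies $\PP v=v$ if and only if
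$\dv(b^\alpha v)=0$. This forces $v$ to be tangent to $\partial\Omega$. When we
speak of convergence, functions on $\cO_t$ are extended by zero.

\begin{theorem}\label{T2}
In the setting of Theorem~$\ref{T1}$, the pair $(u^\eps,\theta^\eps)$ converges
weakly-$\star$ in $L^\infty((0,T)\times\Omega)$ to the solution $(v,\vartheta)$
of \eqref{anel} with data $(\PP u_0,\theta_0)$. If $q_0=0$ and
$\dv(b^\alpha u_0)=0$ in $\Omega$, then $u^\eps\to v$ in $C^0([0,T];\cH)$.
\end{theorem}

\section{Main results}

\subsection{Profiles and norms}

\begin{nota}
For $I=(i_1,\dots,i_j)\in\{1,\dots,d\}^j$ we write $|I|=j$ and
$\partial_I=\partial_{i_1}\cdots\partial_{i_j}$. The array
$(\partial_If)_{|I|=j}$ is denoted by $\nabla^jf$. Repeated indices $i,k,l$ of
components are summed, and $A*B$ is a bilinear expression with constant
coefficients. We set $(\curl w)_{ik}=\partial_kw_i-\partial_iw_k$. All constants
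may depend on $d,\gamma,b,N$.
\end{nota}

\begin{definition}
A \emph{profile} is a pair $(\cO,r)$, where $\cO$ is a smooth bounded connected
open set and $r\in C^\infty(\overline\cO)$ satisfies $r>0$ in $\cO$, and $r=0$,
$\nabla r\ne0$ on $\partial\cO$. A solution is \emph{smooth} if each
$(\cO_t,r(t))$ is a profile, the unknowns are $C^\infty$ in $(t,x)$ up to the
boundary, and the flow of $u$ is a diffeomorphism from $\overline{\cO_0}$ onto
$\overline{\cO_t}$.
\end{definition}

\begin{definition}
Given a profile and $\sigma,\lambda>-1$, set
\[
|f|_\sigma^2=\int_\cO r^\sigma|f|^2\,dx,\qquad
\|f\|_{j,\lambda}^2=\sum_{i=0}^j|\nabla^if|_{\lambda+i}^2 .
\]
The norms of $Q^j$, $V^j$, $W^j$ are $\|\cdot\|_{j,\lambda}$ with
$\lambda=\alpha-1$, $\alpha$, $\alpha+1$ respectively. For a smooth solution of
\eqref{sys}, we use the profile $(\cO_t,r(t))$ and put
\[
\cN(t)=\|q(t)\|_{Q^N}+\|u(t)\|_{V^N}+\|\theta(t)\|_{V^N}+\|q(t)\|_{C^{d+1}} .
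\]
\end{definition}

The last term serves only to fix the geometry of $\cO_t$.

\subsection{The uniform estimate}

\begin{theorem}\label{main}
For every $M_0>0$ there are $\eps_0,T,M>0$ such that the following holds for
$0<\eps\le\eps_0$. Let $(q_0,u_0,\theta_0)\in C^\infty(\overline{\cO_0})$, where
$(\cO_0,b+\eps q_0)$ is a profile, and assume $\cN(0)\le M_0$. Then \eqref{sys}
has a unique smooth solution on $[0,T]$ with these data, and $\cN(t)\le M$ for
all $t\in[0,T]$.
\end{theorem}

For small $\eps$, the data of Theorem~\ref{T1} satisfy these hypotheses by the
implicit function theorem. Lemmas~\ref{emb} and~\ref{geom} show that $\cN$
controls the $C^2$ norm. Hence Theorem~\ref{T1} follows from Theorem~\ref{main}.

\subsection{Convergence}
By a solution of \eqref{anel} with data $(\PP u_0,\theta_0)$ we mean a pair
$(v,\vartheta)\in L^\infty(0,T;W^{1,\infty}(\Omega))$ such that
\begin{equation}\label{anelint}
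v(t)=\PP u_0-\int_0^t\PP(v\cdot\nabla v+\vartheta\nabla b)\,dt',\qquad
\vartheta(t)=\theta_0-\int_0^tv\cdot\nabla\vartheta\,dt' .
\end{equation}

\begin{theorem}\label{limit}
Consider solutions given by Theorem~$\ref{main}$, with $M_0$ fixed, whose data
converge pointwise in $\Omega$ to $(q_0,u_0,\theta_0)$ as $\eps\to0$. Then
\eqref{anelint} has a unique solution, and:
\begin{enumerate}
\item $u^\eps\rightharpoonup v$ weakly-$\star$ in $L^\infty((0,T)\times\Omega)$,
and $\PP u^\eps\to v$ in $C^0([0,T];\cH)$;
\item $(\curl u^\eps,\theta^\eps)\to(\curl v,\vartheta)$ locally uniformly in
$[0,T]\times\Omega$;
\item uniformly for $t\in[0,T]$,
\[
\|u^\eps(t)-v(t)\|_\cH^2+\alpha\int_\Omega b^{\alpha-1}q^\eps(t)^2
\longrightarrow\|u_0-\PP u_0\|_\cH^2+\alpha\int_\Omega b^{\alpha-1}q_0^2 .
\]
\end{enumerate}
\end{theorem}

This contains Theorem~\ref{T2}. The last statement says that no acoustic energy
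is lost at the vacuum boundary. In particular $(q^\eps,u^\eps)$ converges
strongly to $(0,v)$ only for well-prepared data.

\section{Weighted spaces}

\begin{definition}
Let $K\ge1$. A profile is \emph{$K$-regular} if $\cO\subset B(0,K)$,
\[
\|r\|_{C^{d+1}}\le K,\qquad r+|\nabla r|\ge1/K,
\]
and any two points $x,x'\in\cO$ are joined in $\cO$ by a path of length at most
$K|x-x'|$.
\end{definition}

In \S\S\ref{s31}--\ref{s32} the profile is $K$-regular and all functions belong
to $C^\infty(\overline\cO)$. The symbol $\les$ hides a constant depending on $K$
and on the indices. An inclusion of spaces means the corresponding inequality
between norms. We put
\[
\nu=2d+2+\lceil\alpha\rceil,\qquad\text{so that}\qquad N\ge2\nu+4 .
\]

\subsection{Embeddings}\label{s31}
It is clear that $Q^j\subset V^j\subset W^j$, and that $\nabla$ maps $Q^{j+1}$ to
$V^j$ and $V^{j+1}$ to $W^j$.

\begin{lemma}\label{emb}
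If $\sigma,\lambda>-1$, $i\le n$ and $\sigma\ge\lambda+2i-n$, then
\begin{equation}\label{hardy}
|\nabla^if|_\sigma\les\|f\|_{n,\lambda}.
\end{equation}
In particular $V^{j+1}\subset Q^j$ and $W^{j+1}\subset V^j$. Moreover,
\begin{align}
\|f\|_{C^k}&\les\|f\|_{V^n}\qquad\text{if }n\ge2k+2d+\alpha,\label{sob}\\
\|r^{i/2}\nabla^if\|_{L^\infty}&\les\|f\|_{W^{i+\nu}} .\label{sup}
\end{align}
In particular $V^{2\nu}\subset C^{d+2}$.
\end{lemma}

\begin{proof}
We have $1\les r^2+|\nabla r|^2$ and
\[
(\sigma+1)\int r^\sigma|\nabla r|^2f^2=-\int r^{\sigma+1}\dv(f^2\nabla r)
\les|f|_\sigma\bigl(|f|_{\sigma+2}+|\nabla f|_{\sigma+2}\bigr).
\]
This gives Hardy's inequality
\begin{equation}\label{hardy0}
|f|_\sigma\les|f|_{\sigma+2}+|\nabla f|_{\sigma+2}.
\end{equation}
Applying it $n-i$ times yields \eqref{hardy}, since $\sigma+2(n-i)\ge\lambda+n$.

At each $x\in\cO$, either $r(x)\ge1/(2K)$ or $|\nabla r(x)|\ge1/(2K)$. By
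Taylor's formula, $x$ is therefore the vertex of a cone $\Gamma_x\subset\cO$,
whose height and aperture depend only on $K$, such that
\begin{equation}\label{cone}
|x'-x|\les r(x')\qquad\text{for }x'\in\Gamma_x .
\end{equation}
Sobolev's theorem for domains with the cone property \cite[Theorem~4.12]{AF}
gives $\|f\|_{L^\infty}\les\|f\|_{H^d(\cO)}$. Together with \eqref{hardy} for
$\sigma=0$, this proves \eqref{sob}.

Next apply Sobolev's inequality to $r^p\nabla^if$, where $p=\lfloor i/2\rfloor$.
We have to bound $|\nabla^{i+l}f|_\sigma$ with $\sigma=2(p-l')_+$ and
$l+l'\le d$. Since $\sigma\ge i-1-2l'\ge\alpha+1+i+2l-\nu$, estimate
\eqref{hardy} applies with $n=i+\nu$ and $\lambda=\alpha+1$. This proves
\eqref{sup}.
\end{proof}

\subsection{Products and commutators}\label{s32}
For every $\lambda>-1$, estimate \eqref{sup} implies
\begin{equation}\label{P0}
|\nabla^if\,\nabla^lg|_{\lambda+i+l}\les\|f\|_{i,\lambda}\|g\|_{W^{l+\nu}} .
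\end{equation}

\begin{lemma}\label{prod}
Let $Y$ be one of the letters $Q,V,W$. If $n\ge2\nu$ and
$k=k_1+\dots+k_p\le n$, then
\begin{equation}\label{M}
\|f_1\cdots f_p\|_{Y^{n-k}}\les\|f_1\|_{Y^{n-k_1}}\cdots\|f_p\|_{Y^{n-k_p}} .
\end{equation}
If $j\le N$, then
\begin{equation}\label{R}
\|rf\|_{Q^j}\les(1+\|r\|_{Q^N})\|f\|_{W^j}.
\end{equation}
If $n\ge N$ and $2\le l\le\min(j,n)$, then
\begin{equation}\label{C}
|\nabla^lr\,\nabla^{j+1-l}w|_{\alpha+j-1}
\les\|r\|_{Q^{n-1}}\|w\|_{V^j}+\|r\|_{Q^n}\|w\|_{V^{j-1}} .
\end{equation}
If $n\ge N$ and $j\le n+1$, then
\begin{equation}\label{T}
\bigl|[\nabla^j,u\cdot\nabla]f\bigr|_{\alpha+j}
\les\|u\|_{V^j}\|f\|_{V^{n-1}}+\|u\|_{V^{n-1}}\|f\|_{V^j}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{a)} For \eqref{M} it suffices to take $p=2$. Consider a term
$\nabla^if_1\nabla^lf_2$ with $i+l\le n-k$. The numbers $n-k_1-i$ and $n-k_2-l$
are nonnegative and their sum is at least $2\nu$. One of them is thus at least
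$\nu$, and \eqref{P0} applies.

\textbf{b)} We have
$|r\nabla^if|_{\alpha-1+i}=|\nabla^if|_{\alpha+1+i}$. The other terms of
$\nabla^i(rf)$ are of the form $\nabla^a(\nabla r)\nabla^cf$ with $a+c=i-1$, and
their weight is $\alpha+a+c$. They are bounded as in \textbf{a)}, with
$\nabla r\in V^{N-1}$ and $f\in W^j\subset V^{j-1}$. This proves \eqref{R}.

\textbf{c)} If $l<n-\nu$, use \eqref{P0} with $\lambda=\alpha-1$, $f=w$ and
$g=\nabla r$. This gives the bound $\|w\|_{Q^{j-1}}\|\nabla r\|_{W^{n-2}}$. If
$l\ge n-\nu$, use it with $f=r$ and $g=\nabla w$. This gives
$\|r\|_{Q^n}\|w\|_{V^{j-l+\nu+1}}$, where $j-l+\nu+1\le j-1$. Hence \eqref{C}.

\textbf{d)} The commutator is a sum of terms
$\nabla^a(\nabla u)*\nabla^c(\nabla f)$ with $a+c=j-1$. Since
$\min(a,c)+\nu+1\le n/2+\nu+1\le n-1$, estimate \eqref{T} follows from
\eqref{P0} with $\lambda=\alpha+1$.
\end{proof}

\subsection{Profiles near the equilibrium}

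\begin{lemma}\label{geom}
There are $\eta_0\in(0,1]$ and $K_0$ such that every profile with
$\|r-b\|_{C^{d+1}(\overline\cO)}\le\eta\le\eta_0$ is $K_0$-regular and satisfies
\[
\{b>\eta\}\subset\cO\subset\{b>-\eta\}.
\]
\end{lemma}

\begin{proof}
The second inclusion is clear, as is $\partial\cO\subset\{|b|\le\eta\}$. The
bounds on $r$ and $\nabla r$ then follow from Assumption~\ref{assu}.

For some $c>0$, the flow of $\nabla b/|\nabla b|^2$ identifies $\{|b|\le c\}$
with $\partial\Omega\times[-c,c]$, the second coordinate being $b$. If $\eta_0$
is small, the derivative of $r$ along the flow lines is at least $1/2$. So a line
which meets $\overline\cO$ stays in $\cO$ afterwards, and $\cO$ meets
$\{b>\eta\}$. The latter set is connected and disjoint from $\partial\cO$, hence
contained in $\cO$. Therefore $\cO$ is given in the collar by $b>h(y)$,
$y\in\partial\Omega$, and $\|h\|_{C^1}\le C\eta_0$ by the implicit function
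theorem. It follows that $\cO$ is the image of $\Omega$ under a uniformly
bi-Lipschitz map of $\R^d$. This gives the condition on paths.
\end{proof}

\section{Estimates for the acoustic operator}

For $\sigma>0$ we write
\[
\cD_\sigma w=r\dv w+\sigma\nabla r\cdot w=r^{1-\sigma}\dv(r^\sigma w).
\]
In all the integrations by parts below, the boundary terms contain a positive
power of $r$, and so they vanish.

\subsection{The $L^2$ identity}
Suppose that $\cO_t$ is carried by the flow $X$ of a smooth field $u$, and that
$D_tr=-\kappa r\dv u$. Then $r\circ X=r(0)(\det\nabla X)^{-\kappa}$. A change of
variables gives, for $\sigma>-1$,
\begin{equation}\label{transport}
\frac d{dt}\int_{\cO_t}r^\sigma f
=\int_{\cO_t}r^\sigma\bigl(D_tf+(1-\kappa\sigma)f\dv u\bigr).
\end{equation}

\begin{lemma}\label{L2}
Suppose in addition that $\Theta>0$ and $D_t\Theta=0$. Let $\lambda\in\R$, and
let $(s,w)$ be a smooth solution of
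\[
D_ts+\lambda\kappa\cD_\alpha w=F,\qquad D_tw+\lambda\Theta\nabla s=G .
\]
Then $e(s,w)=\int(r^{\alpha-1}s^2+\kappa r^\alpha\Theta^{-1}|w|^2)$ satisfies
\[
\frac{d}{dt}e(s,w)=\int r^{\alpha-1}\bigl(2sF+\kappa s^2\dv u\bigr)
+2\kappa\int r^\alpha\Theta^{-1}w\cdot G .
\]
\end{lemma}

\begin{proof}
Apply \eqref{transport}. The terms containing $\lambda$ add up to
$-2\lambda\kappa\int\dv(r^\alpha sw)$, which is zero.
\end{proof}

\subsection{A degenerate div--curl estimate}
For vector fields $F$ and $G$, put
\[
R_i(G)=\partial_ir\dv G-\partial_lr\,\partial_iG_l,\qquad
B(F,G)=\dv F\dv G-\partial_lF_i\,\partial_iG_l .
\]
Since $B(F,G)=\partial_l(F_l\dv G-F_i\partial_iG_l)$, we have, for $\sigma>0$,
\begin{equation}\label{null}
\sigma\int r^{\sigma-1}F_iR_i(G)=-\int r^\sigma B(F,G).
\end{equation}

Let $|I|=j$ and $\sigma=\alpha+j$. Denote by $I_a$ the index $I$ with its $a$th
entry removed. The part of $\partial_I\cD_\alpha w$ in which $r$ is
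differentiated at most once is
\begin{equation}\label{P}
\begin{aligned}
P_Iw&=r\,\partial_I\dv w+\alpha\nabla r\cdot\partial_Iw
+\sum_{a=1}^j\partial_{i_a}r\,\partial_{I_a}\dv w\\
&=\cD_\sigma\partial_Iw+\sum_{a=1}^jR_{i_a}(\partial_{I_a}w).
\end{aligned}
\end{equation}
We write $P_jw=(P_Iw)_{|I|=j}$. On a $K$-regular profile, \eqref{hardy} gives
\begin{equation}\label{Pbound}
|P_jw|_{\sigma-1}+|\cD_\sigma\partial_Iw|_{\sigma-1}\les\|w\|_{V^{j+1}} .
\end{equation}

\begin{proposition}\label{divcurl}
On a $K$-regular profile we have, for every $j\ge0$,
\[
\|w\|_{V^{j+1}}\les|P_jw|_{\alpha+j-1}+\|\curl w\|_{W^j}+\|w\|_{V^j}.
\]
\end{proposition}

\begin{proof}
Let $\sigma=\alpha+j$ and $G_I=\partial_Iw$. We compute
\[
J=\sum_{|I|=j}\int P_Iw\,\dv(r^\sigma G_I)
\]
from the second form of \eqref{P}. The sign $\simeq$ denotes equality up to an
error bounded by a constant times
$(\|\curl w\|_{W^j}+\|w\|_{V^j})\|w\|_{V^{j+1}}$.

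\textbf{a)} Let $G=G_I$. Integrating by parts the term $\sigma\nabla r\cdot G$ of
$\cD_\sigma G$, we find
\[
\int\cD_\sigma G\,\dv(r^\sigma G)=\int r^{\sigma+1}(\dv G)^2
+\sigma\int r^\sigma G_iR_i(G)-\sigma\int r^\sigma\nabla^2r(G,G).
\]
By \eqref{null}, the right side is
\[
\simeq\int r^{\sigma+1}\Bigl((\dv G)^2-\frac{\sigma}{\sigma+1}B(G,G)\Bigr).
\]
This is the Bochner-type formula for the Hessian of the internal energy
\cite{Ot}.

\textbf{b)} If $j\ge1$, the remaining part of $J$ is the sum over $|I'|=j-1$ of
\[
j\int R_i(U)\,\partial_k(r^\sigma\partial_iU_k)
\simeq-j\int r^\sigma R_i(\partial_kU)\,\partial_iU_k,\qquad U=\partial_{I'}w .
\]
Replacing $\partial_iU_k$ by $\partial_kU_i$ costs at most a constant times
\[
|\nabla^{j+1}w|_{\sigma+1}\,|\nabla^{j-1}\curl w|_{\sigma-1},
\]
which is an admissible error because $W^j\subset V^{j-1}$. We can then apply
\eqref{null} with $F=G=\partial_kU$. This part of $J$ is thus
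\[
\simeq\frac j{\sigma+1}\sum_{|I|=j}\int r^{\sigma+1}B(G_I,G_I).
\]

\textbf{c)} Since $\sigma-j=\alpha$, we have shown that
\[
J\simeq\sum_{|I|=j}\int r^{\sigma+1}
\Bigl((\dv G_I)^2-\frac\alpha{\sigma+1}B(G_I,G_I)\Bigr).
\]
The expression in parentheses is at least
$\frac{\alpha}{\sigma+1}\bigl(|\nabla G_I|^2-\frac12|\curl G_I|^2\bigr)$. On the
other hand, $|J|\les|P_jw|_{\sigma-1}\|w\|_{V^{j+1}}$ by \eqref{Pbound}. The
result follows.
\end{proof}

\section{Estimates independent of the Mach number}

This section is the core of the paper. Its purpose is the following bound.

\begin{proposition}\label{apriori}
There is a nondecreasing function $C(\cdot)$, and for each $M$ there is
$\eps_1(M)>0$, with the following property. Let $M_0\le M$ and
$\eps\le\eps_1(M)$. If a smooth solution of \eqref{sys} satisfies
$\cN(0)\le M_0$ and $\cN\le M$ on $[0,t]$, then
\[
\cN(t)\le C(M_0)+(\sqrt t+\eps)C(M).
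\]
\end{proposition}

\begin{nota}
We choose $\eps_1(M)\le1$ so that $\eps M\le\eta_0$. The profiles are then
$K_0$-regular by Lemma~\ref{geom}. By \eqref{sob} we can also arrange that
$1/2\le\Theta\le2$. We denote by $C_0$ constants independent of $M$. For example,
$\|r\|_{Q^N}\le C_0$. We say that $f=O(\eps^a)$ in a space if its norm there is
at most $\eps^aC(M)$. Finally, we set
\[
Z=\eps D_t,\qquad q^{(k)}=Z^kq,\qquad u^{(k)}=Z^ku,\qquad
\cA w=w\cdot\nabla b+\kappa r\dv w .
\]
\end{nota}

The equations now read
\begin{equation}\label{Zsys}
Zq=-\cA u,\qquad Zu=-\Theta\nabla q-\eps\theta\nabla b,\qquad Z\theta=0,
\end{equation}
and the defect of skew-symmetry appears in the identity
\begin{equation}\label{defect}
\cA w=\kappa\cD_\alpha w-\eps\nabla q\cdot w .
\end{equation}

\subsection{Material derivatives}
The next lemma shows that $Z$ has weight one in the scales $Q$ and $V$. It uses
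the bound on $\cN$ only at the time under consideration.

\begin{lemma}\label{Zlem}
For $0\le k\le N$,
\begin{gather}
q^{(k)}=O(1)\text{ in }Q^{N-k},\qquad u^{(k)}=O(1)\text{ in }V^{N-k},
\label{Z1}\\
q^{(k+1)}+\cA u^{(k)}=O(\eps)\text{ in }Q^{N-k}.\label{Z2}
\end{gather}
For $0\le k\le N-1$,
\begin{equation}\label{Z3}
Z^k\nabla q-\nabla q^{(k)}=O(\eps),\qquad
u^{(k+1)}+\Theta\nabla q^{(k)}=O(\eps)\qquad\text{in }V^{N-k-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ be the flow of $u$ which is the identity at the time considered. Apply
$(\eps\partial_t)^k$ to the chain rule
$\partial_i(f\circ X)=\partial_iX\cdot(\nabla f)\circ X$. This gives
\begin{equation}\label{comm}
Z^k\partial_if=\partial_iZ^kf
-\eps\sum_{l=0}^{k-1}\binom kl\,\partial_iu^{(k-1-l)}\cdot Z^l\nabla f .
\end{equation}
We prove the lemma by induction on $k$, together with
\begin{equation}\label{Z4}
Z^k\nabla u-\nabla u^{(k)}=O(\eps)\text{ in }W^{N-k}.
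\end{equation}
For $k=0$, \eqref{Z1} holds by hypothesis. Suppose that \eqref{Z1} is known up to
order $k$, and the other statements up to order $k-1$. Then, for $l\le k-1$,
\begin{equation}\label{IH}
\nabla u^{(l)},\ Z^l\nabla u=O(1)\text{ in }W^{N-1-l},\qquad
Z^l\nabla q=O(1)\text{ in }V^{N-1-l}.
\end{equation}
In steps \textbf{a)} to \textbf{d)} we use \eqref{M} with $n=N-1$.

\textbf{a)} Take $f=u$ in \eqref{comm}. By \eqref{IH}, each product in the sum is
$O(1)$ in $W^{N-1-(k-1)}$. This proves \eqref{Z4}.

\textbf{b)} Since $Z(rf)=r(Z-\eps\kappa\dv u)f$, we have
\[
Z^k(r\dv u)=r(Z-\eps\kappa\dv u)^k\dv u .
\]
This is $rZ^k\dv u$ plus a linear combination of terms
\[
\eps^{p-1}r\prod_{i=1}^pZ^{k_i}\dv u,\qquad p\ge2,\quad\sum k_i\le k-1 .
\]
The products are $O(1)$ in $W^{N-k}$. By \eqref{Z4} and \eqref{R}, it follows
that $Z^k(r\dv u)-r\dv u^{(k)}=O(\eps)$ in $Q^{N-k}$.

\textbf{c)} For a function $\beta$ of $x$ alone, $Z\beta=\eps u\cdot\nabla\beta$.
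So, for $k\ge1$, both $Z^k\nabla b$ and
$Z^k(u\cdot\nabla b)-u^{(k)}\cdot\nabla b$ are sums of terms
\[
\eps^a\beta*u^{(k_1)}*\dots*u^{(k_p)},\qquad a\ge1,\quad\sum k_i\le k-1,
\]
where $\beta$ is a derivative of $b$. Since $V^{N-k_i}\subset Q^{N-1-k_i}$, these
terms are $O(\eps)$ in $Q^{N-k}$. Together with \textbf{b)}, this proves
\eqref{Z2}.

\textbf{d)} Let $k\le N-1$ and take $f=q$ in \eqref{comm}. We have
$\nabla u^{(k-1-l)}=O(1)$ in $W^{N-k+l}\subset V^{N-1-(k-l)}$. By \eqref{IH},
each product in the sum is $O(1)$ in $V^{N-1-k}$. This is the first half of
\eqref{Z3}.

\textbf{e)} By \eqref{M} with $n=N$, multiplication by $\theta$ is bounded on
$V^j$ for $j\le N$. So \eqref{Zsys} and \textbf{c)} give, for all $k\le N$,
\begin{equation}\label{Z5}
u^{(k+1)}+\Theta Z^k\nabla q=-\eps\theta Z^k\nabla b=O(\eps)\text{ in }V^{N-k}.
\end{equation}
The second half of \eqref{Z3} follows.

Finally, $\cA$ maps $V^{j+1}$ to $Q^j$ for $j<N$, by \eqref{R} and \eqref{hardy}.
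Hence, if $k<N$, \eqref{Z2} and \eqref{Z3} imply \eqref{Z1} at order $k+1$.
\end{proof}

\subsection{The corrected unknown}
At the order $k=N$, two terms are not controlled. One is $\nabla q\cdot u^{(N)}$,
which comes from \eqref{defect}. The other is the term $l=0$ of \eqref{comm}. A
single change of unknown removes both. Set
\[
s^{(k)}=q^{(k)}\quad\text{for }k<N,\qquad
s^{(N)}=q^{(N)}-\eps\nabla q\cdot u^{(N-1)} .
\]
Since $u^{(N-1)}=O(1)$ in $V^1\subset Q^0$, we have
\begin{equation}\label{sq}
s^{(N)}-q^{(N)}=O(\eps)\text{ in }Q^0 .
\end{equation}

\begin{lemma}\label{good}
For $0\le k\le N$,
\[
Zs^{(k)}+\kappa\cD_\alpha u^{(k)}=O(\eps)\text{ in }Q^0,\qquad
Zu^{(k)}+\Theta\nabla s^{(k)}=O(\eps)\text{ in }V^0 .
\]
Consequently $\bigl|\frac d{dt}e(s^{(k)},u^{(k)})\bigr|\le C(M)$.
\end{lemma}

\begin{proof}
For $k<N$ we have $u^{(k)}=O(1)$ in $Q^0$, and the two relations follow from
\eqref{Z2}, \eqref{defect} and \eqref{Z3}.

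Let $k=N$. By \eqref{defect},
\[
Zs^{(N)}+\kappa\cD_\alpha u^{(N)}
=q^{(N+1)}+\cA u^{(N)}-\eps(Z\nabla q)\cdot u^{(N-1)} .
\]
The right side is $O(\eps)$ in $Q^0$, by \eqref{Z2} and because
$Z\nabla q=O(1)$ in $V^{N-2}\subset L^\infty$.

Next take $f=q$ and $k=N$ in \eqref{comm}. For $l\ge1$ the two factors are $O(1)$
in $V^{l-1}$ and $V^{N-1-l}$. Their product is $O(1)$ in $V^0$, by \eqref{M} with
$n=N-2$. The term $l=0$ is
\[
\partial_iu^{(N-1)}\cdot\nabla q
=\partial_i\bigl(u^{(N-1)}\cdot\nabla q\bigr)-u^{(N-1)}\cdot\nabla\partial_iq,
\]
and $\nabla^2q$ is bounded. Hence $Z^N\nabla q-\nabla s^{(N)}=O(\eps)$ in $V^0$,
and \eqref{Z5} gives the second relation.

The last assertion follows from Lemma~\ref{L2} with $\lambda=1/\eps$.
\end{proof}

\subsection{Vorticity and entropy}
The momentum equation can be written as
\begin{equation}\label{mom}
D_tu=-\eps^{-1}\nabla q-\theta\nabla r .
\end{equation}
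Let $\omega=\curl u$. Then
\begin{equation}\label{vort}
\begin{aligned}
D_t\nabla^j\omega&=\nabla^j(\nabla\theta*\nabla r)-[\nabla^j\curl,u\cdot\nabla]u,\\
D_t\nabla^j\theta&=-[\nabla^j,u\cdot\nabla]\theta .
\end{aligned}
\end{equation}
By \eqref{M}, $\nabla\theta*\nabla r=O(1)$ in $W^{N-1}$. The commutators are
bounded by \eqref{T}. So \eqref{transport} shows that the time derivatives of
$\|\omega\|_{W^{N-1}}^2$ and $\|\theta\|_{V^N}^2$ are at most $C(M)$. We define
\[
E=\sum_{k=0}^Ne(s^{(k)},u^{(k)})+\|\omega\|_{W^{N-1}}^2+\|\theta\|_{V^N}^2 .
\]
At $t=0$ we apply \eqref{Z1} and \eqref{sq} with $M_0$ in place of $M$. With
Lemma~\ref{good}, we conclude that
\begin{equation}\label{Ebound}
E(t)\le C(M_0)+tC(M).
\end{equation}

\subsection{End of the proof of Proposition~\ref{apriori}}
It remains to recover the space derivatives. For $k+j\le N$ put
\[
x_{k,j}=\|q^{(k)}\|_{Q^j}+\|u^{(k)}\|_{V^j}.
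\]
By \eqref{sq}, $x_{k,0}\le C_0\sqrt E+\eps C(M)$. We claim that, for
$k+j\le N-1$,
\begin{equation}\label{rec}
x_{k,j+1}\le C_0\bigl(x_{k,j}+x_{k+1,j}+\sqrt E\bigr)+\eps C(M).
\end{equation}

\textbf{a)} Since $\Theta-1=\eps^2\theta$, \eqref{Z3} gives
\begin{equation}\label{grad}
u^{(k+1)}+\nabla q^{(k)}=O(\eps)\text{ in }V^{N-k-1}.
\end{equation}
As $\|q^{(k)}\|_{Q^{j+1}}\le\|q^{(k)}\|_{Q^0}+\|\nabla q^{(k)}\|_{V^j}$, this
proves the part of \eqref{rec} which concerns $q^{(k)}$.

\textbf{b)} By the Leibniz rule and \eqref{P}, the difference
\[
P_jw-\alpha\nabla^j\cA w-\alpha\eps\,\partial_iq\,\nabla^jw_i
\]
is a sum of terms $\nabla^lr*\nabla^{j+1-l}w$ with $2\le l\le j$, and
$\nabla^lb*\nabla^{j+1-l}w$ with $2\le l\le j+1$. By \eqref{C}, its norm
$|\cdot|_{\alpha+j-1}$ is at most $C_0\|w\|_{V^j}$. Take $w=u^{(k)}$, which is
$O(1)$ in $V^{j+1}\subset Q^j$. Using \eqref{Z2}, we get
\[
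|P_ju^{(k)}|_{\alpha+j-1}\le C_0(x_{k+1,j}+x_{k,j})+\eps C(M).
\]
If $k=0$, then $\|\curl u^{(k)}\|_{W^j}\le\sqrt E$. If $k\ge1$, then
\eqref{grad} at order $k-1$ shows that $\curl u^{(k)}=O(\eps)$ in $W^{N-k-1}$.
Proposition~\ref{divcurl} now completes the proof of \eqref{rec}.

By induction on $j$, we obtain $x_{0,N}\le C_0\sqrt E+\eps C(M)$. By \eqref{sob},
the same bound holds for $\cN$. Proposition~\ref{apriori} follows from
\eqref{Ebound}.\qed

\section{Existence on a uniform time interval}

\subsection{Smooth solutions at fixed Mach number}
We need an existence theorem which allows for a force and a variable entropy, and
we include a proof. As in \cite{IT}, the solution is built by time steps which
combine a regularization and a transport.

Let $g$ be a vector field on $\R^d$ which is bounded together with all its
derivatives. Consider
\begin{equation}\label{fixed}
D_tr+\kappa r\dv u=0,\qquad D_tu+\Theta\nabla r=g,\qquad D_t\Theta=0 .
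\end{equation}
System \eqref{eulerr} has this form once $\eps^{-2}\Theta$ is renamed $\Theta$. A
\emph{state} $S=(\cO,r,u,\Theta)$ consists of a profile and of
$u,\Theta\in C^\infty(\overline\cO)$. It is $K$-regular if its profile is, and if
$K^{-1}\le\Theta\le K$. We put
$\|S\|_n=\|r\|_{Q^n}+\|u\|_{V^n}+\|\Theta\|_{V^n}$.

\begin{proposition}\label{local}
Given $g$, $K$ and $R$, there is $T_0>0$ such that every $K$-regular state $S_0$
with $\|S_0\|_N\le R$ is the initial value of a smooth solution of \eqref{fixed}
on $[0,T_0]$. Smooth solutions with $\Theta>0$ are determined by their initial
values.
\end{proposition}

The energy to be used is suggested by \eqref{null}. Define
\[
[\nabla^jv,\nabla^jw]_j=\nabla^jv\cdot\nabla^jw
+\frac j{\alpha+j}\sum_{|I'|=j-1}B(\partial_{I'}v,\partial_{I'}w),
\]
where the last term is absent if $j=0$. This is a symmetric bilinear form with
constant coefficients, and $[A,A]_j\ge\frac\alpha{\alpha+j}|A|^2$. For a state
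$S$ and a vector field $w$, put
\begin{gather*}
\langle v,w\rangle_n=\sum_{j=0}^n\int r^{\alpha+j}[\nabla^jv,\nabla^jw]_j,\qquad
\cG_n(w)=\sum_{j=0}^n\int r^{\alpha+j-1}\Theta\,\nabla^jr\cdot P_jw,\\
\cE_n(S)=\sum_{j=0}^n\int r^{\alpha+j-1}\Theta|\nabla^jr|^2
+\kappa\langle u,u\rangle_n+\|\Theta\|_{V^n}^2 .
\end{gather*}
Then $\cE_n(S)$ is equivalent to $\|S\|_n^2$. For an integer $m\ge2$, let
\[
L_m=r\Delta+\frac m2\nabla r\cdot\nabla .
\]
We call \emph{free motion} the evolution
\begin{equation}\label{free}
D_tr+\kappa r\dv u=0,\qquad D_tu=0,\qquad D_t\Theta=0 .
\end{equation}
It is solved explicitly, since its flow is $x\mapsto x+tu(0,x)$.

\begin{lemma}\label{three}
Let $n\ge N$ and let $S$ be $2K$-regular. Denote by $C_n$ constants which depend
only on $n,K,g$ and a bound for $\|S\|_{n-1}$. Denote by $C'$ constants which may
also depend on $m$ and on a bound for $\|S\|_n$.

\textbf{a)} We have $|\cG_n(w)|\le C'\|w\|_{V^{n+1}}$ and
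\[
\bigl|\langle g-\Theta\nabla r,w\rangle_n-\cG_n(w)\bigr|
\le C_n(1+\|S\|_n)\|w\|_{V^n}.
\]

\textbf{b)} There are $m_n$ and $c_n>0$, independent of $S$, such that for
$m\ge m_n$,
\[
\langle L_mw,w\rangle_n\le-c_n\|w\|_{V^{n+1}}^2+C'\|w\|_{V^n}^2 .
\]

\textbf{c)} During a free motion,
\begin{gather*}
\Bigl|\frac{d}{dt}\cE_n+2\kappa\cG_n(u)\Bigr|\le C_n(1+\cE_n),\\
\Bigl|\frac d{dt}\|u\|_{V^{n+1}}^2\Bigr|+\Bigl|\frac d{dt}\cG_n(u)\Bigr|
\le C'\bigl(1+\|u\|_{V^{n+1}}^2\bigr).
\end{gather*}
\end{lemma}

\begin{proof}
Let $j\le n$ and $\sigma=\alpha+j$. By \eqref{sob}, the $C^{d+2}$ norms of $r$,
$u$ and $\Theta$ are at most $C_n$.

\textbf{a)} The first bound is \eqref{Pbound}. For the second, insert the second
form of \eqref{P} into $\cG_n$. Integrate by parts the term containing
$\cD_\sigma$. Apply \eqref{null} to the other terms, with
$F=\Theta\nabla\partial_{I'}r$ and $G=\partial_{I'}w$. The result is
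\[
\int r^{\sigma-1}\Theta\nabla^jr\cdot P_jw
=-\int r^\sigma\Theta[\nabla^j\nabla r,\nabla^jw]_j
+\int r^\sigma\nabla\Theta*\nabla^jr*\nabla^jw .
\]
It remains to bound $|\nabla^l\Theta\,\nabla^{j-l}\nabla r|_\sigma$ for
$1\le l\le j$. One of the numbers $l$ and $j-l$ is at most $n/2$, and
$n/2+\nu+1\le n-1$. So \eqref{P0} gives the bound $C_n\|S\|_n$.

\textbf{b)} Let $A=\nabla^jw$. We have
\[
\nabla^jL_mw=L_mA+\nabla r*\nabla A+\sum_{l=2}^{j+1}\nabla^lr*\nabla^{j+2-l}w,
\]
and the coefficients of $\nabla r*\nabla A$ do not depend on $m$. Two
integrations by parts give
\begin{align*}
\int r^\sigma[L_mA,A]_j={}&-\int r^{\sigma+1}[\partial_kA,\partial_kA]_j\\
&-\frac{m-2\sigma-2}4\int\bigl(\sigma r^{\sigma-1}|\nabla r|^2
+r^\sigma\Delta r\bigr)[A,A]_j .
\end{align*}
If $m$ is large, Young's inequality absorbs the contribution of
$\nabla r*\nabla A$ into half of the first term and the term containing
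$|\nabla r|^2$.

By \eqref{C} at order $j+1$, the terms of the sum with $l\le n$ contribute at
most $C'\|w\|_{V^{n+1}}\|w\|_{V^n}$. The only other term has $j=n$ and $l=n+1$.
After one integration by parts, its contribution is at most
\[
C'\|w\|_{C^2}\,|\nabla^nr|_{\sigma-1}\bigl(|A|_{\sigma-1}+|\nabla A|_{\sigma+1}\bigr)
\le C'\|w\|_{V^n}\|w\|_{V^{n+1}} .
\]
We sum over $j$ and use Young's inequality again.

\textbf{c)} Differentiating the equation for $r$ gives, for $j\ge1$,
\begin{equation}\label{Dr}
D_t\nabla^jr+\kappa P_ju=\sum_{l=2}^j\nabla^lr*\nabla^{j+1-l}u .
\end{equation}
For $j=0$ the right side is the bounded function $u\cdot\nabla r$. By \eqref{C},
the right side has norm $|\cdot|_{\sigma-1}$ at most $C_n(1+\|S\|_n)$. Also,
$D_t\nabla^jf=-[\nabla^j,u\cdot\nabla]f$ for $f=u$ and $f=\Theta$. The estimates
of $\cE_n$ and of $\|u\|_{V^{n+1}}$ now follow from \eqref{transport} and
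\eqref{T}.

To estimate the derivative of $\cG_n(u)$, it suffices to show that
\[
|P_ju|_{\sigma-1}+|D_t\nabla^jr|_{\sigma-1}+|D_tP_ju|_{\sigma-1}
\le C'(1+\|u\|_{V^{n+1}}).
\]
The first two terms are covered by \eqref{Pbound} and \eqref{Dr}. For the third,
note that $|D_tr|\le C'r$ and $|D_t\nabla r|\le C'$. We are left with
$|D_t\nabla^{j+1}u|_{\sigma+1}$ and $|D_t\nabla^ju|_{\sigma-1}$. The former is
bounded by \eqref{T}. The latter is bounded by \eqref{hardy0} and \eqref{T},
since $\nabla D_t\nabla^ju=D_t\nabla^{j+1}u+\nabla u*\nabla^{j+1}u$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{local}$]
\textsc{Step 1:} The scheme. Let $\delta>0$ and $\tau=\delta^2$. Given a state
$S$, Lemma~\ref{ell} provides $w\in C^\infty(\overline\cO)$ such that
\begin{equation}\label{step}
w-\tau\delta L_mw=u+\tau(g-\Theta\nabla r).
\end{equation}
Replace $u$ by $w$, and let the state move freely for a time $\tau$. Call the
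result $S^+$, and repeat. The trajectories $X(t,y)$, $y\in\overline{\cO_0}$, are
continuous and piecewise linear in $t$, and
\begin{equation}\label{lag}
r\circ X=r_0(\det\nabla X)^{-\kappa},\qquad\Theta\circ X=\Theta_0 .
\end{equation}

\textsc{Step 2:} The geometry. Let $\Lambda_N=\cE_N(S_0)+1$. Suppose that the
scheme is defined up to a time $t\le T_0$, and that its states are $2K$-regular
with $\cE_N\le\Lambda_N+1$. By \eqref{sob}, $\|u\|_{C^{d+2}}\le C(K,R)$. Hence
$X$, $\nabla X$ and $(\nabla^jr)\circ X$ for $j\le d+1$ have time derivatives
bounded by $C(K,R)$.

If $T_0$ is small in terms of $K$ and $R$, we get $|\nabla X-I|\le1/(5K)$. The
condition on paths in $\cO_0$ then gives
\[
\tfrac45|y-y'|\le|X(t,y)-X(t,y')|\le\tfrac65|y-y'| .
\]
After decreasing $T_0$ again, we see that $X(t)$ is a diffeomorphism onto its
image and that the states are $\frac32K$-regular. So the scheme can be continued,
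with $2K$-regular states, as long as the bound on $\cE_N$ holds.

\textsc{Step 3:} The energy over one step. Fix $\bar n\ge N$, numbers
$\Lambda_n$ for $N<n\le\bar n$, and $m\ge\max_{N\le n\le\bar n}m_n$. Suppose that
$\cE_n(S)\le\Lambda_n$ for $N\le n\le\bar n$. We claim that, if $\delta$ is small
enough in terms of these quantities, then $\cE_n\le\cE_n(S)+1$ during the step,
and
\begin{equation}\label{onestep}
1+\cE_n(S^+)\le(1+C_n\tau)\bigl(1+\cE_n(S)\bigr).
\end{equation}

We have
$\langle w,w\rangle_n-\langle u,u\rangle_n\le2\langle w-u,w\rangle_n$. So
\eqref{step} and Lemma~\ref{three} give
\begin{multline}\label{A}
\langle w,w\rangle_n-\langle u,u\rangle_n+2c_n\tau\delta\|w\|_{V^{n+1}}^2\\
\le2\tau\cG_n(w)+C'\tau\delta\|w\|_{V^n}^2+C_n\tau(1+\|S\|_n)\|w\|_{V^n}.
\end{multline}
Since $2\tau\cG_n(w)\le c_n\tau\delta\|w\|_{V^{n+1}}^2+C'\delta$, we first obtain
\[
\langle w,w\rangle_n\le\langle u,u\rangle_n+C'\delta,\qquad
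\tau\|w\|_{V^{n+1}}\le C'\sqrt\delta .
\]
We now use part \textbf{c)} of the lemma. As long as $\cE_n\le\Lambda_n+1$ during
the free motion, we have $\|u(t)\|_{V^{n+1}}\le C'(1+\|w\|_{V^{n+1}})$. Hence
$\cE_n$ increases by at most $C'\sqrt\delta$. By continuity, the first claim
holds for small $\delta$.

Using part \textbf{c)} once more, the increase of $\cE_n$ during the free motion
is at most
\[
-2\kappa\tau\cG_n(w)+C'\tau^2\bigl(1+\|w\|_{V^{n+1}}^2\bigr)
+C_n\tau\bigl(2+\cE_n(S)\bigr).
\]
Add this to \eqref{A} multiplied by $\kappa$. The terms $\cG_n(w)$ cancel. Since
$\tau^2=\delta\cdot\tau\delta$, the term $C'\tau^2\|w\|_{V^{n+1}}^2$ is absorbed
for small $\delta$. The other terms containing $C'$ are then at most $\tau$. This
proves \eqref{onestep}.

\textsc{Step 4:} Convergence. In \eqref{onestep}, the constant $C_N$ depends on
$\Lambda_N$, and $C_n$ for $n>N$ depends on $\Lambda_{n-1}$. Neither depends on
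$\bar n$, $m$ or $\delta$. Decrease $T_0$, in terms of $g,K,R$, so that
$e^{C_NT_0}(1+\cE_N(S_0))\le1+\Lambda_N$. Define successively
\[
\Lambda_n=e^{C_nT_0}\bigl(1+\cE_n(S_0)\bigr),\qquad n>N .
\]
For each $\bar n$, choose $m$ and then $\delta$ as in Step~3, with
$m\delta\le1/\bar n$ and $T_0/\tau$ an integer. The scheme is then defined on
$[0,T_0]$, and $\cE_n\le\Lambda_n+1$ for $N\le n\le\bar n$.

Let $\bar n\to\infty$. By \eqref{sob}, each $C^k$ norm of $(r,u,\Theta)$ stays
bounded. By Gronwall's lemma, so does each $C^k$ norm of $X(t)$ and
$\partial_tX(t)$. Moreover, by \eqref{step},
\[
\partial_tX(t)=u_0+\tau\sum_{0\le l\tau\le t}
(g-\Theta\nabla r)\bigl(l\tau,X(l\tau)\bigr)+O(m\delta).
\]
By \eqref{lag}, $(g-\Theta\nabla r)\circ X$ is a fixed smooth function of
$(y,X,\nabla X,\nabla^2X)$. By Ascoli's theorem, a subsequence of the maps $X$
converges in $C^0([0,T_0];C^k)$ for every $k$. The limit satisfies
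$\partial_t^2X=(g-\Theta\nabla r)\circ X$, so it is also smooth in time. It is a
diffeomorphism onto its image by Step~2, and with \eqref{lag} it defines a smooth
solution.

\textsc{Step 5:} Uniqueness. Let two smooth solutions $S$ and $S'$ agree at
$t=0$. It is enough to show that they agree for small $t$. Extend
$(r',u',\Theta')$ smoothly to $\R^d$. For small $t$ and $x\in\cO_t$, the distance
from $x$ to $\cO'_t$ is at most $C|r'-r|(t,x)$. Hence the extension solves
\eqref{fixed} in $\cO_t$ up to an error $O(|r'-r|^2)$. The difference
$U=(s,w,\chi)=(r'-r,u'-u,\Theta'-\Theta)$ therefore satisfies, in $\cO_t$,
\begin{align*}
|D_ts+\kappa\cD_\alpha w|&\le C\bigl(|s|+\|U\|_{C^1}^2\bigr),\\
|D_tw+\Theta\nabla s|+|D_t\chi|&\le C\bigl(|w|+|\chi|+\|U\|_{C^1}^2\bigr).
\end{align*}
Let $a=1+(d+\alpha)/2$ and $0<h\le1$. Compare $U$ with its Taylor polynomial of
degree $\lceil a\rceil$ at $x$, on the cone $\Gamma_x$ contracted by the factor
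$h$. By \eqref{cone} and the equivalence of norms on polynomials,
\[
\|U\|_{C^1}\le C\bigl(h^{-a}|U|_\alpha+h^a\bigr).
\]
Optimizing in $h$ gives $\|U\|_{C^1}^2\le C|U|_\alpha$. By Lemma~\ref{L2} and
\eqref{transport}, the function $y=e(s,w)+|\chi|_\alpha^2$ satisfies $y'\le Cy$.
Thus $U=0$, and the two solutions coincide.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $C(\cdot)$ be the function of Proposition~\ref{apriori}. Put
$M=\max\{M_0,C(M_0)\}+2$. Then choose $T>0$ and $\eps_0\le\eps_1(M)$ such that
\[
(\sqrt T+\eps_0)C(M)\le1 .
\]
Fix $\eps\le\eps_0$. By Proposition~\ref{local}, there is a unique maximal smooth
solution, defined on an interval $[0,T^\star)$. The function $\cN$ is continuous.
If $t\le T$ and $\cN\le M$ on $[0,t]$, then $\cN(t)\le M-1$ by
Proposition~\ref{apriori}. Hence $\cN\le M$ on $[0,T]\cap[0,T^\star)$.

On this interval, the states $(\cO_t,r,u,\eps^{-2}\Theta)$ are $K$-regular and
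have norm $\|\cdot\|_N$ at most $R$, where $K$ and $R$ depend only on $\eps$ and
$M$. Proposition~\ref{local} continues the solution from any of these times by a
fixed amount $T_0$. Therefore $T^\star>T$.\qed

\section{Passage to the limit}

We prove Theorem~\ref{limit}. By Lemmas~\ref{emb} and~\ref{geom}, the unknowns
are bounded in $C^2(\overline{\cO_t})$, and
\[
\Omega_\eps:=\{b>\eps M\}\subset\cO_t\subset\{b>-\eps M\}.
\]

\textsc{Step 1:} Uniqueness for \eqref{anelint}. If $\PP v=v$, then
$\int b^\alpha v\cdot\nabla|f|^2=0$ for every Lipschitz function $f$. So the
difference $(w,\chi)$ of two solutions satisfies
\[
\frac d{dt}\int b^\alpha(|w|^2+\chi^2)\le C\int b^\alpha(|w|^2+\chi^2),
\]
and it vanishes. It is therefore enough to argue along subsequences.

\textsc{Step 2:} Compactness. We have
$u\cdot\nabla u=\omega u+\frac12\nabla|u|^2$. Integrating \eqref{mom} in time, we
get in $\Omega_\eps$
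\[
u^\eps(t)=h^\eps(t)+\nabla\phi^\eps(t),\qquad
h^\eps(t)=u^\eps(0)-\int_0^t(\omega^\eps u^\eps+\theta^\eps\nabla r^\eps)\,dt' ,
\]
for some function $\phi^\eps$. By \eqref{vort}, the functions $h^\eps$,
$\omega^\eps$, $\theta^\eps$ and $\nabla\theta^\eps$ are bounded together with
their first derivatives in $(t,x)$. Along a subsequence they converge locally
uniformly in $[0,T]\times\Omega$, and $u^\eps$ converges weakly-$\star$. Call $v$
and $\vartheta$ the limits of $u^\eps$ and $\theta^\eps$. They belong to
$L^\infty(0,T;W^{2,\infty}(\Omega))$.

In each of the products $\omega^\eps u^\eps$ and $u^\eps\cdot\nabla\theta^\eps$,
one factor converges strongly. Hence $\vartheta$ satisfies the second equation of
\eqref{anelint}, and $h^\eps$ tends to
\[
h(t)=u_0-\int_0^t\bigl((\curl v)v+\vartheta\nabla b\bigr)\,dt' .
\]

\textsc{Step 3:} The momentum equation. By Lemma~\ref{geom}, the profile
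$(\Omega_\eps,b-\eps M)$ is $K_0$-regular. Since $\nabla\phi^\eps(t)$ is bounded,
$\phi^\eps(t)$ is uniformly Lipschitz, and it extends to $\Omega$ with the same
constant. Extend $h^\eps$ by zero. Then $u^\eps-h^\eps-\nabla\phi^\eps$ is
bounded in $\Omega$ and vanishes outside a set of measure $O(\eps)$. It follows
that $\PP u^\eps\to\PP h$ in $C^0([0,T];\cH)$.

By \eqref{transport},
$\frac d{dt}\int(r^\eps)^\alpha\varphi=\int(r^\eps)^\alpha u^\eps\cdot\nabla\varphi$
for smooth, hence for Lipschitz, functions $\varphi$ of $x$. Since
$r^\eps\to b_+$ uniformly, we get $\PP v=v$. Therefore $v=\PP h$, which is the
first equation of \eqref{anelint}. This proves (1) and (2).

\textsc{Step 4:} The acoustic energy. Omitting the index $\eps$, put
\[
\Pi(t)=\frac1{\eps^2}\int_{\R^d}\Bigl(\frac{\alpha}{\alpha+1}r^{\alpha+1}
-br^\alpha+\frac1{\alpha+1}b_+^{\alpha+1}\Bigr)dx .
\]
By \eqref{transport} and an integration by parts,
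$\Pi'=\eps^{-1}\int r^\alpha u\cdot\nabla q$. With \eqref{mom}, this gives
\begin{equation}\label{cons}
\frac d{dt}\Bigl(\int r^\alpha|u|^2+2\Pi\Bigr)
=-2\int r^\alpha\theta\,u\cdot\nabla r .
\end{equation}
The region $\{b\le2\eps M\}$ contributes $O(\eps^\alpha)$ to $\Pi$. Elsewhere the
integrand is
\[
\alpha\int_b^r(z-b)z^{\alpha-1}\,dz
=\frac\alpha2\,\eps^2q^2b^{\alpha-1}\bigl(1+O(\eps/b)\bigr).
\]
Since $b^{\alpha-1}$ is integrable on $\Omega$, we obtain
$2\Pi=\alpha\int_\Omega b^{\alpha-1}q^2+o(1)$ uniformly in time. Integrating
\eqref{cons}, we find that, uniformly in $t$,
\begin{multline*}
\|u^\eps(t)\|_\cH^2+\alpha\int_\Omega b^{\alpha-1}q^\eps(t)^2\\
\longrightarrow\|u_0\|_\cH^2+\alpha\int_\Omega b^{\alpha-1}q_0^2
-2\int_0^t\!\!\int_\Omega b^\alpha\vartheta\,v\cdot\nabla b .
\end{multline*}
By \eqref{anelint}, the last term equals $\|v(t)\|_\cH^2-\|\PP u_0\|_\cH^2$.
Finally, $\|u^\eps-v\|_\cH^2=\|u^\eps\|_\cH^2-\|v\|_\cH^2+o(1)$, because
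$\PP u^\eps\to v$. This proves (3).\qed

\appendix
\section{A degenerate elliptic equation}

The following lemma was used to solve \eqref{step}. The proof relies on the
familiar device of viewing an operator of Bessel type as the radial part of an
operator in more variables.

\begin{lemma}\label{ell}
Let $(\cO,r)$ be a profile, $m\ge2$ an integer and $\lambda>0$. For every
$f\in C^\infty(\overline\cO)$, there is $w\in C^\infty(\overline\cO)$ such that
$w-\lambda L_mw=f$.
\end{lemma}

\begin{proof}
The set $\Sigma=\{(x,z)\in\overline\cO\times\R^m:|z|^2=r(x)\}$ is a smooth
compact manifold without boundary. Consider the vector fields
\[
Y_{aj}=z_a\partial_{x_j}+\tfrac12\partial_jr\,\partial_{z_a},\qquad
J_{ac}=z_a\partial_{z_c}-z_c\partial_{z_a}.
\]
They are divergence free and annihilate $|z|^2-r$. So they are tangent to
$\Sigma$, and skew-symmetric for the measure $d\Sigma/|\nabla(|z|^2-r)|$.

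Where $z\ne0$, these fields span the tangent space of $\Sigma$. Where $z=0$, the
$Y_{aj}$ span the $z$-directions, and the brackets
\[
[Y_{1j},Y_{1k}]=\tfrac12(\partial_jr\,\partial_{x_k}-\partial_kr\,\partial_{x_j})
\]
span the tangent space of $\partial\cO$. H\"ormander's theorem \cite{Ho} states
that a sum of squares of vector fields, plus a function, is hypoelliptic when the
fields and their brackets span the tangent space at every point. It thus applies
to $\mathcal L-\lambda^{-1}$, where $\mathcal L=\sum Y_{aj}^2+\sum J_{ac}^2$.

The Lax--Milgram lemma gives a weak solution of
$\tilde w-\lambda\mathcal L\tilde w=f(x)$, and this solution is smooth. Smooth
solutions are unique, and $\mathcal L$ commutes with the orthogonal
transformations of $z$. Hence $\tilde w(x,z)=w(x)$ for some function $w$, which
is smooth in $\cO$.

Near $\partial\cO$, use coordinates $(y,r)$ with $y\in\partial\cO$. Then $(y,z)$
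are coordinates on $\Sigma$, and $\tilde w(y,z_1,0,\dots,0)$ is smooth and even
in $z_1$. By Whitney's theorem \cite{Wh}, it is a smooth function of
$(y,z_1^2)$. So $w\in C^\infty(\overline\cO)$. Finally, $\mathcal L=L_m$ on
functions of $x$.
\end{proof}

\end{document}
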